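\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newcommand{\A}{\mathbb A}
\newcommand{\pone}{{\mathbb P^1}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\X}{\mathscr X}
\newcommand{\W}{\mathscr W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Th}{\operatorname{Th}}
\newcommand{\bpi}{\boldsymbol\pi}
\newcommand{\Si}{\Sigma^\infty}
\newcommand{\one}{\mathbf 1}
\newcommand{\KMW}{\mathbf K^{\mathrm{MW}}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\fib}{fib}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
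\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmintro}{Theorem}
\theoremstyle{definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{remintro}[thmintro]{Remark}

\title{\bf The $\pone$-suspension sequence in $\A^1$-homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an EHP sequence for $\pone$-suspension in unstable $\A^1$-homotopy theory over an infinite perfect field of characteristic not $2$. It is exact throughout the metastable range, and that range cannot be enlarged in general. The method also treats suspension by $\Gm$ or by any other motivic sphere. Our main tool is a configuration space model for infinite $\pone$-loop spaces. In characteristic $0$ the model is valid in all degrees, and gives motivic forms of May's approximation theorem and of the Snaith splitting.
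\end{abstract}

\tableofcontents

\section{Introduction}
For an $(n-1)$-connected complex $K$, the EHP sequence of G.W.~Whitehead expresses the relative homotopy groups of $K\to\Omega\Sigma K$, in degrees up to $3n-2$, in terms of $K\wedge K$. Milgram \cite{Mi} did the same for iterated suspensions, with a quadratic construction in place of $K\wedge K$. Both results can be read off from the configuration space models of loop spaces due to James, May \cite{May} and Segal \cite{Se}. These models split stably by a theorem of Snaith \cite{Sn}.

Asok, Wickelgren and Williams \cite{AWW} proved Whitehead's theorem for the \emph{simplicial} suspension of a motivic space. Wickelgren and Williams \cite{WW} extended their sequence to all degrees for spheres, after localizing at $2$, and Devalapurkar and Haine \cite{DH} gave a proof of the metastable sequence in any $\infty$-topos. However, motivic stable homotopy theory is obtained by inverting $\pone$, and none of these results concerns $\pone$-suspension.

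For $\pone$-suspension, the closest earlier result is the Freudenthal theorem of Asok, Bachmann and Hopkins \cite{ABH}. Write $O(c,q)$ for their class of weakly $S^c\wedge\Gm^{\wedge q}$-cellular spaces. If $\X\in O(c,q)$ with $c,q\ge2$, they show that the fiber of $\X\to\Omega_\pone\Sigma_\pone\X$ lies in $O(c+\min(c,q)-1,2q)$. This holds in characteristic $0$, and in characteristic $p$ after inverting $p$. Thus suspension is an isomorphism on $\A^1$-homotopy sheaves in degrees up to $c+\min(c,q)-2$. To our knowledge, the fiber has not been identified beyond this range.

The purpose of this paper is to identify it in the metastable range. Let $D_2^1\X$ be the space of unordered pairs of distinct points of $\A^1$ labelled by $\X$ (see Section~\ref{ss:conf}), and write $\bpi^s_i$ for $\pone$-stable homotopy sheaves.

\begin{thmintro}[See Theorem \ref{thm:EHP} and Propositions \ref{prop:third} and \ref{prop:sharp}]
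\label{intro:EHP}
Let $k$ be an infinite perfect field of characteristic not $2$. Suppose $\X\in O(c,q)$ with $c,q\ge2$, and set $t=c+2\min(c,q)-2$. There is a natural exact sequence
\[
\bpi_t(\X)\xrightarrow{\mathrm E}\bpi_t(\Omega_\pone\Sigma_\pone\X)\xrightarrow{\mathrm H}\bpi^s_t(D^1_2\X)\xrightarrow{\mathrm P}\bpi_{t-1}(\X)\xrightarrow{\mathrm E}\cdots.
\]
In general it cannot be prolonged to the left.
\end{thmintro}

Theorem~\ref{thm:EHP} gives a similar sequence for suspension by any motivic sphere, and one for the stabilization map $\X\to Q\X:=\Omega^\infty_\pone\Sigma^\infty_\pone\X$. For the sphere $S^1$ the third term is $\X\wedge\X$, as in \cite{AWW}. The role played there by the James construction is played here by the space $C\X$ of finite \'etale subschemes of $\A^\infty$ labelled by $\X$. In characteristic $0$, this space describes $Q\X$ with no restriction on degrees.

\begin{thmintro}[See Theorem \ref{thm:approx}]
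\label{intro:approx}
Let $k$ have characteristic $0$. For $\X\in O(1,1)$, for example any $\pone$-suspension, there are natural equivalences
\[
\Si Q\X\simeq\Si C\X\simeq\bigvee_{r\ge1}\Si D_r\X,
\]
where $D_r$ is the $r$-th motivic extended power. If $\X\in O(2,2)$, the scanning map $C\X\to Q\X$ is itself an equivalence.
\end{thmintro}

For the spheres $(\pone)^{\wedge n}$, the third term in Theorem~\ref{intro:EHP} is stably a wedge of two spheres. This describes the first degree in which suspension can fail to be an isomorphism.

\begin{thmintro}[See Theorem \ref{thm:spheres}]
For $k$ as in Theorem \ref{intro:EHP} and $n\ge2$, there is an exact sequence
\[
\KMW_{2n}\oplus\KMW_{2n+1}\xrightarrow{\mathrm P}\bpi_{2n-1}\big((\pone)^{\wedge n}\big)\xrightarrow{\mathrm E}\bpi_{2n}\big((\pone)^{\wedge n+1}\big)_{-1}\longrightarrow0.
\]
\end{thmintro}

\begin{remintro}
We do not prove that labelled configurations in $\A^N$ model $\Omega^N_\pone\Sigma^N_\pone\X$ in all degrees for finite $N$, and we do not treat characteristic $2$. In odd characteristic we control $C\X\to Q\X$ only through its quadratic part.
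\end{remintro}

We finish the introduction with the sources of the method. We start from the theorem of Garkusha and Panin \cite{GP} that framed correspondences compute $Q$. Replacing a framed correspondence by its first-order data is an idea from \cite{EHKSY}, and smooth models for framed correspondences were constructed by Druzhinin \cite{Dr}. Our model is an \'etale sheaf on an affine space of polynomial maps. We filter its suspension spectrum by the number of zeros, in the spirit of Vassiliev's resolution of discriminants \cite{Va} and Arone's model for the Goodwillie tower of a mapping space \cite{Ar}. We use the norms of \cite{BH}, the extended powers of \cite{BEH}, and the conservativity results recalled in Section~\ref{ss:cell}.

The Freudenthal theorem of \cite{ABH} is not used. Its consequence for homotopy sheaves is reproved along the way, without inverting the characteristic. For a different approach to $\pone$-loop spaces at the characteristic, see the recent work of Bachmann and Hopkins \cite{BHop}.

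\subsubsection*{Notation}
Throughout, $k$ is infinite, perfect and of characteristic not $2$. A space is a pointed motivic space over $k$, and fibers and cofibers are homotopy fibers and cofibers. We put $S^{c+q\alpha}=S^c\wedge\Gm^{\wedge q}$ and $T=\A^1/\Gm\simeq\pone$. The functor $\Si$ is $\pone$-stabilization. Homotopy sheaves are $\A^1$-homotopy sheaves, and $\bpi_{i+j\alpha}=(\bpi_i)_{-j}$ is the $j$-fold contraction \cite[Theorem 6.13]{Mo}. The term $c$-connective means $(c-1)$-connected. We use the six operations for $\SH$ freely. For a smooth $k$-scheme $S$, we write $S_\sharp$ for the left adjoint of pullback from $k$ to $S$.

\section{Configuration spaces}
Section~\ref{ss:cell} recalls what we need about weak cellularity. Section~\ref{ss:conf} defines the functor $C$ and the scanning map $C\to Q$. Section~\ref{ss:dev} reduces the study of this map to spaces of the form $T^n\wedge Y_+$.

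\subsection{Weak cellularity}
\label{ss:cell}
Let $c\ge1$ and $q\ge0$. The nullification of a connected space is formed by repeatedly attaching cones along all maps from the spaces $S^{i+q\alpha}\wedge U_+$, with $i\ge c$ and $U$ smooth. The space lies in $O(c,q)$ if its nullification is contractible. This class is denoted $O(S^{c+q,q})$ in \cite{ABH}, and we use the following facts from \cite[\S3]{ABH}.
\begin{itemize}
\item The class $O(c,q)$ consists of $c$-connective spaces, and is closed under colimits and cofiber extensions.
\item We have $S^{a+b\alpha}\wedge O(c,q)\subset O(c+a,q+b)$, and the Thom space of a bundle of rank $n$ lies in $O(n,n)$.
\item The functor $Q$ preserves $O(c,q)$ when $c,q\ge2$.
\end{itemize}
If $\X\in O(c,q)$, the definition shows that $\Sigma\X=*/\X$ is built by colimits and cofiber extensions from the spaces $S^{i+q\alpha}\wedge U_+$ with $i>c$.

Put $\SH(c,q)=S^{c+q\alpha}\wedge\SH(k)^{\mathrm{veff}}$. This is the class of spectra that are $c$-connective and $q$-effective, and the effective cover $f_q$ preserves connectivity \cite[Proposition 4]{B1}. By the last paragraph, $\Si O(c,q)\subset\SH(c,q)$.

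We need one consequence of the conservativity of $\Gm$-stabilization \cite{BY,B2}, in the form given in \cite[\S2.2 and Amplification 4.1.12]{ABH}: \emph{the first non-zero homotopy sheaf of a space in $O(2,2)$ is the degree $0$ part of a homotopy module}. It yields the following Whitehead theorem in the style of \cite[\S4]{ABH}.

\begin{prop}
\label{prop:whitehead}
Let $c,q\ge2$. If $\W\in O(2,2)$ and $\Si\W\in\SH(c,q)$, then $\W\in O(c,q)$.
\end{prop}

\begin{proof}
The nullification $\mathscr L$ of $\W$ satisfies both hypotheses. Suppose it is not contractible, and write its first non-zero homotopy sheaf as $\bpi_i\mathscr L=\mathbf M_0$, with $\mathbf M_*$ a homotopy module. The Postnikov map $\mathscr L\to K(\mathbf M_0,i)$ is adjoint to a non-zero map $\Si\mathscr L\to\Sigma^i\mathbf M_*$. But every map from an object of $\SH(c,q)$ to $\Sigma^i\mathbf M_*$ vanishes. For $i<c$ this holds by connectivity. For $i\ge c$ it holds because $\mathbf M_{-q}=\bpi_{i+q\alpha}\mathscr L=0$.
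\end{proof}

Finally, we use homotopy excision (see \cite[\S3.3]{AWW} and the references there) in the following form. Let $\X\to\X'$ be a map of simply connected spaces, where $\X$ is $c$-connective and $\X'/\X$ is $c'$-connective. Then $\bpi_i(\X',\X)\to\bpi_i(\X'/\X)$ is bijective for $i\le c+c'-2$ and surjective for $i=c+c'-1$.

\subsection{Labelled configurations and scanning}
\label{ss:conf}
Let $\Conf_r^N$ be the smooth scheme of closed subschemes of $\A^N$ that are finite \'etale of degree $r$ over the base. Let $\varpi:I\to\Conf^N_r$ be the universal one. The norm $\varpi_\otimes$ of \cite{BH} is symmetric monoidal, extends Weil restriction, and commutes with sifted colimits, base change and $\Si$. It preserves very effective spectra, and $\varpi_\otimes T=\Th(\cO_I)$. Set
\[
D_r^N\X=(\Conf_r^N)_\sharp\,\varpi_\otimes(\X_I),\qquad D_r\X=\colim_N D_r^N\X.
\]
Since $\colim_N\Conf_r^N$ is a model of $B_{\text{\'et}}\Sigma_r$, the space $D_r\X$ is the motivic extended power of \cite{BEH}.

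For $Y$ smooth and affine, let $V_r$ be the smooth scheme of pairs $(I,y)$ with $I\in\Conf_r^N$ and $y:I\to Y$. Then $D_r^N(T^n\wedge Y_+)$ is the Thom space of $\cO_I^{\,n}$ over $V_r$.

\begin{construction}
Let $\X$ be a Nisnevich sheaf of pointed sets. For smooth $S$, consider pairs $(I,x)$ with $I\subset\A^N_S$ finite \'etale over $S$ and $x\in\X(I)$. Identify $(I\sqcup I',x)$ with $(I,x|_I)$ when $x|_{I'}=*$. Let $C^N\X$ be the associated sheaf, and let $C^N_{\le r}\X$ be the subsheaf generated by the pairs with $\deg I\le r$. Extend these functors degreewise to simplicial sheaves, and omit $N$ to denote the colimit over $N$.

There are evident assembly maps $A\wedge C^N\X\to C^N(A\wedge\X)$, which preserve the filtration.
\end{construction}

\begin{lem}
\label{lem:conf}
\begin{enumerate}
\item The functors $C^N$ and $C^N_{\le r}$ preserve motivic equivalences and sifted colimits. We have $C^N_{\le1}\X\simeq\X$ and $C^N_{\le r}\X/C^N_{\le r-1}\X\simeq D_r^N\X$.
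\item There is a natural equivalence $\Si C\X\simeq\bigvee_{r\ge1}\Si D_r\X$.
\item The map $C(\X\vee\X')\to C\X\times C\X'$ is an $S^1$-stable equivalence.
\item If $\X\in O(c,q)$, then $\Si D_r\X\in\SH(c+(r-1)\min(c,q),rq)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $U$ be henselian local. A finite \'etale $U$-scheme $I$ is a disjoint union of henselian local schemes $I_\beta$. So the stalk of $C^N_{\le r}\X$ at $U$ is obtained from that of $C^N_{\le r-1}\X$ by attaching, for each $I$ of degree $r$, the product $\prod_\beta\X(I_\beta)$ along its fat wedge. Hence our functors preserve local equivalences and sifted homotopy colimits.

By assembly, they also preserve naive $\A^1$-homotopy equivalences. They therefore send $\X\to\mathrm{Sing}^{\A^1}\X$ to a motivic equivalence. Motivic localization is an infinite composite of $\mathrm{Sing}^{\A^1}$ and Nisnevich localization, so they preserve motivic equivalences. The functors $C^N_{\le r}/C^N_{\le r-1}$ and $D^N_r$ preserve sifted colimits and agree on the spaces $Y_+$, so they agree. Finally $C^N_{\le 1}\X=\A^N_+\wedge\X$.

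(2) There is a tautological map $D_r(\X_+)\to C_{\le r}\X$, whose composite with the projection to $D_r\X$ is induced by $\X_+\to\X$. The map $\Si\X_+\to\Si\X$ has a natural section, and $\Si D_r$ factors through $\Si$. This splits the filtration.

(3) By (1) we may take $\X=Y_+$ and $\X'=Y'_+$. At level $N$, the map is then the inclusion of the pairs of disjoint configurations. Its complement has codimension at least $N$, so its cofiber is $N$-connective by purity. Now let $N$ tend to infinity.

(4) Write $\Si\X=S^{c-q}\wedge T^q\wedge E$ with $E$ very effective. Then $\varpi_\otimes(T^q\wedge E)$ is a $T^{rq}$-suspension of a very effective spectrum. The space $\varpi_\otimes S^1$ is a simplicial finite \'etale scheme whose non-degenerate simplices, apart from the base point, lie in degrees $1,\dots,r$. Finite \'etale schemes are self-dual. So $\varpi_\otimes S^1$ is a suspension of a very effective spectrum, and its inverse $\varpi_\otimes S^{-1}$ is an $r$-fold desuspension of one. We obtain $\SH(c-q+rq,rq)$ if $c\ge q$, and $\SH(rc,rq)$ if $c\le q$.
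\end{proof}

Let $\Fr_N\X=\underline{\mathrm{Hom}}_*((\pone)^{\wedge N},\X\wedge T^N)$, computed in sheaves of sets, and let $\Fr\X=\colim_N\Fr_N\X$. Motivic localization of the target gives a map $\Fr\X\to Q\X$.

\begin{thm}[Garkusha--Panin]
\label{thm:GP}
For $Y$ smooth and $n\ge1$, the map $\Fr(T^n\wedge Y_+)\to Q(T^n\wedge Y_+)$ is a motivic equivalence.
\end{thm}

\begin{proof}
By \cite[Theorem 4.1]{GP}, the motivic localizations of the sources form a $\pone$-spectrum that is stably equivalent to $\Si Y_+$ and is an $\Omega$-spectrum in positive degrees. The same is true of the targets. The maps in question form a map of spectra under $\Si Y_+$.
\end{proof}

\begin{construction}[Scanning]
Take $(I,x)\in C^N\X(S)$, and let $\iota:I\to\A^N$ be the inclusion. Removing the off-diagonal part of $I\times_SI$ from $\A^N_I$ gives an \'etale neighborhood of $I$ in $\A^N_S$. Write $u=(u_1,\dots,u_N)$ for the coordinates on $\A^N$. On this neighborhood, $(x,u-\iota)$ defines a map to $\X\wedge T^N$ that is trivial away from $I$. Extending it by the base point gives a section of $\Fr_N\X$. We obtain natural maps
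\[
C^N\X\to\Fr_N\X,\qquad C\X\to\Fr\X\to Q\X.
\]
They commute with assembly, and the second restricts to the unit $\X\to Q\X$ on $C_{\le1}\X$.
\end{construction}

\subsection{D\'evissage}
\label{ss:dev}
For connected $\X$, let $K(\X)$ be the cofiber of $\Si C\X\to\Si Q\X$.

\begin{lem}
\label{lem:dev}
Let $\cS$ be either $0$ or $\SH(a,b)$ with $a,b\ge0$.
\begin{enumerate}
\item The class of connected spaces $\X$ with $K(\X)\in\cS$ is closed under colimits and cofiber extensions.
\item For connected $\X$, we have $K(\X)\in\cS$ if and only if $K(\Sigma\X)\in\Sigma\cS$.
\end{enumerate}
For $\cS=0$, the same holds with $S^1$-spectra in place of $\pone$-spectra.
\end{lem}

\begin{proof}
Write $\langle-\rangle$ for closure under colimits, extensions, and smash products with suspension spectra. We first show that a connective spectrum $K$ with $K\in\langle\cS,\Sigma K\rangle$ lies in $\cS$. By iteration, $K\in\langle\cS,\Sigma^jK\rangle$ for every $j$. If $\cS=0$, then $K$ is infinitely connective, hence zero. Otherwise $K$ is $a$-connective. The functor $E\mapsto E/f_bE$ preserves colimits and connectivity and kills $\cS$. So $K/f_bK$ is infinitely connective, and $K$ is $b$-effective.

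Put $R=\Si_+C$ and $R'=\Si_+Q$. Both functors preserve sifted colimits and send wedges to smash products. For $R$ this is Lemma~\ref{lem:conf}. For $R'$, note that the zeroth $S^1$-spectrum functor preserves colimits and connectivity, and that $\Omega^\infty$ commutes with sifted colimits of connective sheaves of spectra. Closure under colimits follows.

Let $\W\to\X$ be a map of connected spaces. Then $\X/\W$ is the realization of a simplicial space with terms $\X\vee\W^{\vee j}$. The skeletal filtration of $K(\X/\W)$ therefore has as its $j$-th layer the $j$-fold suspension of the cofiber of
\[
R(\X)\wedge\bar R(\W)^{\wedge j}\longrightarrow R'(\X)\wedge\bar R'(\W)^{\wedge j}.
\]
Here the bars denote reduced suspension spectra, which lie in $\langle\Sigma\one\rangle$. The zeroth layer is $K(\X)$, and the others lie in $\langle\Sigma^2K(\X),\Sigma K(\W)\rangle$. Thus
\[
K(\X)\in\langle K(\X/\W),K(\W),\Sigma K(\X)\rangle,
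\]
and (1) follows from the first paragraph. If $\X=*$, the zeroth layer vanishes, the first is $\Sigma K(\W)$, and the others lie in $\langle\Sigma^3K(\W)\rangle$. This gives (2) in the same way. The argument for $S^1$-spectra is identical.
\end{proof}

\section{The approximation theorem}
This section contains the geometric part of the paper. In Section~\ref{ss:filt} we filter the suspension spectrum of the sheaf of labelled subsets of a finite morphism. In Section~\ref{ss:poly} we show that such sheaves approximate framed correspondences. Section~\ref{ss:comp} compares the resulting filtration with that of $C^N$. We fix an integer $m\ge1$ such that $m!$ is invertible in $k$.

\subsection{Labelled subsets of a finite morphism}
\label{ss:filt}
A constructible \'etale sheaf of sets on a scheme is an \'etale algebraic space over it. Such a space is Nisnevich locally a scheme. It therefore defines a relative motivic space, compatibly with base change.

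Let $S$ be of finite type over $k$, let $\pi:Z\to S$ be finite, and let $\cY\to Z$ be affine and \'etale. Put $\cE=\pi_*(\cY\sqcup Z)$. A section of $\cE$ over $S'\to S$ is an open and closed subset $Z''\subset Z_{S'}$ together with a lift $Z''\to\cY$. The empty subset is the base point. When $S$ is smooth, $S_\sharp\Si\cE=\Si(\cE/S)$.

Let $\lambda_r:\Lambda_r\to S$ be the quasi-finite scheme of pairs $(I,y)$, where $I$ is a closed subscheme of $Z$, finite \'etale of degree $r$ over the base, and $y:I\to\cY$ is a lift. If $\pi$ is unramified, let $\cE_{\le r}\subset\cE$ be the open subspace on which the geometric fibers of $Z''$ have at most $r$ points.

\begin{prop}
\label{prop:filt}
There are objects $F_m\to\dots\to F_0=\Si\cE$ of $\SH(S)$ and fiber sequences
\[
F_r\longrightarrow F_{r-1}\longrightarrow\lambda_{r!}\one\qquad(1\le r\le m)
\]
with the following properties.
\begin{enumerate}
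\item They are natural in $\cY$ and commute with base change in $S$. They do not change if $Z$ is replaced by $Z_{\mathrm{red}}$, or by an open and closed subscheme containing the image of $\cY$.
\item If $\pi$ is unramified, then $F_r\to\Si(\cE/\cE_{\le r})$ is an equivalence.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1: the construction.} For $1\le a\le m$, let $R_a$ be the quotient by $\Sigma_a$ of the $a$-fold fiber power $Z^a$ over $S$. It is finite over $S$, and its formation commutes with base change because $a!$ is invertible. Its geometric points are the effective cycles of degree $a$ in the fibers of $Z$.

For non-empty $J\subset\{1,\dots,m\}$, let $R_J\subset\prod_{a\in J}R_a$ be the locus where all the cycles have the same support. This locus is closed, as one sees after pulling back to $\prod Z^a$. Give it the reduced structure, and write $\rho_J:R_J\to S$ for the projection. Let $I_J\subset Z\times_SR_J$ be the common support. Push $\cY|_{I_J}$ forward to $R_J$ and add a disjoint base point. Call the resulting sheaf $\cG_J$. Its stalk at a point with support $I$ is $(\prod_{z\in I}\cY_z)_+$. If $\emptyset\ne J\subset J'$, then $\cG_J$ pulls back to $\cG_{J'}$.

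Put $R_\emptyset=S$ and $\cG_\emptyset=\cE$. Define $\rho_J^*\cE\to\cG_J$ by restricting a labelled subset to $I_J$ if it contains $I_J$, and sending it to the base point otherwise. The condition of containing $I_J$ is open and closed. Indeed, this can be checked after a finite surjective base change over which $I_J$ is a finite union of sections.

The pairs $(R_J,\cG_J)$ form a strictly commutative cube, so we get a cube $J\mapsto\rho_{J*}\Si\cG_J$ in $\SH(S)$. Let $F_r$ be the total fiber of its restriction to the subsets of $\{1,\dots,r\}$. Property (1) follows from proper base change and the invariance of $\SH$ under nil-immersions.

\textbf{Step 2: the layers.} Let $u_J:R_{J\cup\{r\}}\to R_{\{r\}}$ be the projection. Then $F_r$ is the fiber of a map $F_{r-1}\to\rho_{\{r\}*}L$, where $L$ is the total fiber of the cube
\[
J\longmapsto u_{J*}u_J^*\Si\cG_{\{r\}},\qquad J\subset\{1,\dots,r-1\}.
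\]
Let $j:R^\circ\to R_{\{r\}}$ be the open locus of cycles supported at $r$ distinct points. Over $R^\circ$, the source of $u_J$ is empty for $J\neq\emptyset$. So $j^*L=j^*\Si\cG_{\{r\}}=\Si_+\Lambda_r$.

Now let $x$ be a point of $R_{\{r\}}$ whose support has $s<r$ geometric points. There is exactly one cycle of degree $s$ with this support. So the reduced fiber of $u_{\{s\}}$ over $x$ is the spectrum of a purely inseparable extension $\kappa'$ of $\kappa(x)$. If $z\in Z^r$ lies over $x$, then selecting $s$ distinct coordinates of $z$ embeds $\kappa'$ in $\kappa(z)$. The extension $\kappa(z)/\kappa(x)$ is Galois, since $r!$ is invertible. Hence $\kappa'=\kappa(x)$.

It follows that, after pullback to $x$, all edges of the cube in the direction $s$ are equivalences. So $x^*L=0$. Pullbacks to points are jointly conservative, so $L=j_!j^*L$, and $\rho_{\{r\}*}L=\lambda_{r!}\one$.

\textbf{Step 3: the unramified case.} By (1) we may assume that $S$ is the spectrum of a field. Then $Z$ is \'etale, $R^\circ$ is open and closed, and $\Si\cE=\bigvee_{s\ge1}\Si_+\Lambda_s$. Write $\rho:R^\circ\to S$ for the projection. The map $F_{r-1}\to\lambda_{r!}\one$ is the restriction of the map
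\[
h:\Si\cE\longrightarrow\rho_*\Si_+\Lambda_r
\]
in the cube. The map $h$ vanishes on the summands with $s<r$. On the summand $s=r$, it is the canonical equivalence $\rho_\sharp\simeq\rho_*$ for the finite \'etale map $\rho$.

By induction, $F_{r-1}$ projects isomorphically to $\bigvee_{s\ge r}\Si_+\Lambda_s$. The fiber $F_r$ therefore projects isomorphically to $\bigvee_{s>r}\Si_+\Lambda_s$.
\end{proof}

The next two lemmas let us compute with these layers when the base is smooth.

\begin{lem}
\label{lem:dim}
Let $P$ be smooth of pure dimension, let $\lambda:\Lambda\to P$ be separated of finite type, and let $\cG$ be a pointed constructible sheaf on $\Lambda$. If $\dim\Lambda\le\dim P-e$, then $P_\sharp\lambda_!\Si\cG\in\SH(e,e)$.
\end{lem}

\begin{proof}
Since $k$ is perfect, localization reduces us to the case where $\Lambda$ is smooth and connected. Purity then gives $P_\sharp\lambda_!\simeq\Lambda_\sharp\Sigma^\nu$. Here $\nu=\lambda^*T_P-T_\Lambda$ is a virtual bundle of rank at least $e$, and it is Zariski locally trivial.
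\end{proof}

\begin{lem}
\label{lem:trans}
Let $\lambda:\Lambda\to P$ and $f:S\to P$ be morphisms of smooth quasi-projective schemes, with $P$ an affine space. Let $\Lambda'\subset S\times_P\Lambda$ be open and smooth of the expected dimension, with projections $\lambda':\Lambda'\to S$ and $g:\Lambda'\to\Lambda$. Suppose $\Lambda'$ and $\Lambda$ are affine bundles over a smooth scheme $V$, and $g$ is a $V$-morphism. Then the natural map
\[
S_\sharp\lambda'_!\one\longrightarrow S_\sharp f^*\lambda_!\one\longrightarrow P_\sharp\lambda_!\one
\]
is an equivalence.
\end{lem}

\begin{proof}
Put $\nu=\lambda^*T_P-T_\Lambda$, and let $E\in\SH(k)$. Maps from $P_\sharp\lambda_!\one$ to $E$ are maps $\one_\Lambda\to\lambda^!E_P$. The purity transformation $\Sigma^{-\nu}E_\Lambda\to\lambda^!E_P$ is invertible, since $\Lambda$ and $P$ are smooth. It is compatible with tor-independent base change \cite[Theorem 3.3.2 and \S4.3]{DJK}, and the dimension hypothesis gives tor-independence along $\Lambda'$.

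So our map induces the pullback $g^*$ on $\nu$-twisted $E$-cohomology. The twist is pulled back from $V$, because $T_P$ is trivial and $T_\Lambda$ is an extension of bundles pulled back from $V$. By homotopy invariance, $g^*$ is an equivalence.
\end{proof}

\subsection{A polynomial model for framed correspondences}
\label{ss:poly}
Fix $n,N\ge1$ and an affine scheme $Y$ with an \'etale map $\epsilon:Y\to\A^M$. Put $\X=T^n\wedge Y_+$. By Voevodsky's lemma \cite[\S3]{GP}, a section of $\Fr_N\X$ over $S$ consists of the following data, up to refinement:
\begin{itemize}
\item a closed subset $Z\subset\A^N_S$ that is finite over $S$;
\item an \'etale neighborhood $W$ of $Z$;
\item maps $\varphi:W\to\A^{N+n}$ and $g:W\to Y$ with $Z=\varphi^{-1}(0)$.
\end{itemize}

Let $\cB(S)$ be the set of triples $(Z,\bar\varphi,y)$ of the following kind. The first entry is a closed subscheme of $\A^N_S$, finite over $S$, with ideal $\cI$. The second is an $(N+n)$-tuple of generators of $\cI/\cI^2$, and the third is a map $y:Z\to Y$. Passing to the zero scheme of $\varphi$ defines a map of presheaves $\Fr_N\X\to\cB$.

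Let $P_d$ be the affine space of polynomial maps $(\varphi,\psi):\A^N\to\A^{N+n}\times\A^M$ such that the polynomials
\[
\varphi_i-u_i^d\quad(i\le N),\qquad\varphi_i\quad(i>N),\qquad\psi_j\quad(j\le M)
\]
all have total degree less than $d$. The zero scheme $Z_d\subset\A^N\times P_d$ of $\varphi$ is finite over $P_d$. Let $\cY_d\to Z_d$ be the pullback of $\epsilon$ along $\psi$, and let $\cE_d\to P_d$ be the sheaf of labelled subsets. Sending $(\varphi,\psi,Z'',y)$ to $(Z'',\varphi\bmod\cI^2,y)$ defines a map $\cE_d/P_d\to\cB$.

Replacing $\varphi_i$ by $\varphi_i+\varphi_i^2$ for $i\le N$ gives a map $P_d\to P_{2d}$. The scheme $Z_d$ is open and closed in the pullback of $Z_{2d}$, so we get a map $\cE_d\to\cE_{2d}$ over $\cB$. From now on, $d$ runs through the numbers $2^jm$ with $j\ge1$.

\begin{lem}
\label{lem:poly}
The maps $\Fr_N\X\to\cB$ and $\colim_d\cE_d/P_d\to\cB$ are motivic equivalences.
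\end{lem}

\begin{proof}
Since $P_d$ is contractible, we may replace $\cE_d/P_d$ by $\cE_d$. It suffices to show that each map becomes an $\A^1$-equivalence after pullback along any $b=(Z,\bar\varphi,y):S\to\cB$ with $S$ smooth and affine.

The fiber of $\cE_d$ over $b$ consists of the $(\varphi,\psi)$ in $P_d$ such that $\varphi\equiv\bar\varphi\bmod\cI^2$ and $\psi|_Z=\epsilon y$. Indeed, by Nakayama's lemma, $Z$ is then open and closed in the zero scheme of $\varphi$. For large $d$, the monomials of degree less than $d$ span $\cO/\cI^2$ over $\cO(S)$, so the fiber has a section. Straight lines contract the fiber onto this section.

For $\Fr_N\X$, choose such a pair $(\varphi,\psi)$. A suitable open subset of $\A^N_S\times_{\psi,\A^M}Y$ is an \'etale neighborhood of $Z$, and this gives a section. Two lifts $(\varphi,g)$ and $(\varphi',g')$ of a pullback of $b$ are joined by the homotopy
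\[
(1-\tau)\varphi+\tau\varphi',\qquad(1-\tau)\epsilon g+\tau\epsilon g'.
\]
The first expression lifts $\bar\varphi$, so it cuts out $Z\times\A^1$ on some neighborhood. The second lifts uniquely to a germ of a map to $Y$ extending $y$, because $\epsilon$ is \'etale. The homotopy is natural, so it contracts the fiber onto the section.
\end{proof}

\subsection{Comparison with configuration spaces}
\label{ss:comp}
We retain the notation of Section~\ref{ss:poly}.

\begin{prop}
\label{prop:key}
Assume that $k$ has characteristic $0$ or that $m=2$, and put $e=(m+1)n$. The cofiber of $\Si C^N_{\le m}\X\to\Si\Fr_N\X$ lies in $\SH(e,e)$.
\end{prop}

\begin{proof}
Write $P=P_d$, and apply Proposition~\ref{prop:filt} to $\cY_d\to Z_d\to P$. For $r\le m$, the scheme $\Lambda_r$ consists of the tuples $(\varphi,\psi,I,y)$ with $(I,y)\in V_r$, $\varphi|_I=0$ and $\psi|_I=\epsilon y$. By interpolation, it is an affine bundle over $V_r$. Its dimension is $\dim P-rn$.

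\textbf{Step 1: the remainder $P_\sharp F_m$ lies in $\SH(e,e)$.} Stratify $P$ by smooth connected locally closed subschemes $w:W\to P$ of two types. On the first type, the reduction of $Z_d|_W$ is \'etale over $W$. On the second type, the generic fiber has a point with inseparable residue field; this occurs only in characteristic $p\ge3$. It suffices to show that $P_\sharp w_!w^*F_m\in\SH(e,e)$ for each stratum.

On a stratum of the first type, Proposition~\ref{prop:filt}(2) shows that $w^*F_m$ is the suspension spectrum of a pointed constructible sheaf. It vanishes unless $\varphi$ has at least $m+1$ distinct zeros along $W$. The tuples consisting of a point of $P$ and $m+1$ distinct zeros of $\varphi$ form a scheme of dimension $\dim P-e$, again by interpolation. So Lemma~\ref{lem:dim} applies.

On a stratum of the second type we have $m=2$. The generic geometric fiber of $Z_d|_W$ has a point of length at least $p\ge3$. It therefore contains a subscheme of length $3$ supported at one point. Such subschemes of $\A^N$ form a family of dimension $3N-2$, and each imposes $3(N+n)$ independent conditions on $\varphi$. So $W$ has codimension at least $3n+2$. Now $F_2$ is an iterated extension of $\Si\cE_d$, $\Sigma^{-1}\lambda_{1!}\one$ and $\Sigma^{-1}\lambda_{2!}\one$. By Lemma~\ref{lem:dim},
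\[
P_\sharp w_!w^*F_2\in\SH(3n+1,3n+2)\subset\SH(e,e).
\]

\textbf{Step 2: a splitting of $C^N_{\le m}\X$.} For $1\le r\le m$, let $S_r$ be the scheme of tuples $(\varphi,\psi,I,y)\in P_{2m}\times V_r$ such that, along $I$,
\[
\varphi_1=\dots=\varphi_N=0,\qquad
\partial\varphi_i/\partial u_j=\delta_{ij}\quad(i\le N+n,\ j\le N),\qquad
\psi=\epsilon y.
\]
Put $v=(\varphi_{N+1},\dots,\varphi_{N+n})|_I$. Polynomials of degree less than $2m$ realize arbitrary first-order jets at $r$ points. Hence $v$ makes $S_r$ an affine bundle over the total space of $\cO_I^{\,n}\to V_r$. Let $S_r^0$ be the preimage of the zero section. It has codimension $rn$, and it is an affine bundle over $V_r$.

Let $Z'\subset I$ be the zero scheme of $v$. It is finite and unramified over $S_r$. Apply Section~\ref{ss:filt} to $\cY'=Z'\to S_r$, and denote the resulting objects by primes. Thus $\cE'$ is the sheaf of open and closed subsets $Z''\subset Z'$, and $\Lambda'_r=S_r^0$.

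Given $Z''$, label $I$ by $(v,y)$ away from $Z'\smallsetminus Z''$, and by the base point away from $Z''$. The two rules agree on the overlap, where $v\neq0$. This defines a map $\cE'/S_r\to C^N_{\le r}\X$, which sends $\cE'_{\le r-1}$ into $C^N_{\le r-1}\X$.

The section $Z''=Z'$ embeds $S_r$ in $\cE'$ as an open neighborhood of the complement of $\cE'_{\le r-1}$. That complement is $S_r^0$. By excision and homotopy invariance, the induced map
\[
\cE'/\cE'_{\le r-1}\simeq S_r/(S_r\smallsetminus S_r^0)\longrightarrow\Th_{V_r}(\cO_I^{\,n})=D_r^N\X
\]
is an equivalence.

Put $M_r=(S_r)_\sharp F'_{r-1}$. By Proposition~\ref{prop:filt}(2), the composite
\[
M_r\longrightarrow\Si(\cE'/S_r)\longrightarrow\Si C^N_{\le r}\X\longrightarrow\Si D_r^N\X
\]
is an equivalence. Hence $\bigvee_{r\le m}M_r\simeq\Si C^N_{\le m}\X$. The same proposition gives $F'_r=0$, so that $M_r\simeq(S_r)_\sharp\lambda'_{r!}\one$.

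\textbf{Step 3: the comparison.} Let $f:S_r\to P_{2m}\to P$ be the projection followed by the transition maps. The transition maps preserve the conditions defining $S_r$. By the Jacobian condition, $I$ is open and closed in the zero scheme of $\varphi_1,\dots,\varphi_N$. So $Z'$ is open and closed in $f^*Z_d$, and $y$ gives an open immersion $\cY'\to f^*\cY_d$. We obtain maps $\cE'/S_r\to\cE_d/P$, compatible as $d$ varies.

The two composites
\[
\cE'/S_r\to\cE_d/P\to\cB,\qquad\cE'/S_r\to C^N_{\le r}\X\to\Fr_N\X\to\cB
\]
are equal. Indeed, near $I$, Taylor expansion gives $\varphi\equiv(u-\iota,v)$ modulo the square of the ideal of $I$.

By Proposition~\ref{prop:filt}(1), the map $M_r\to P_\sharp F_0$ lifts to $P_\sharp F_{r-1}$. Its projection to the $r$-th layer is the natural map
\[
(S_r)_\sharp\lambda'_{r!}\one\longrightarrow P_\sharp\lambda_{r!}\one.
\]
Here $\Lambda'_r=S_r^0$ is open in $f^*\Lambda_r$ and smooth of the expected dimension. Both $\Lambda'_r$ and $\Lambda_r$ are affine bundles over $V_r$. So this map is an equivalence by Lemma~\ref{lem:trans}.

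Thus $\bigvee_{r\le m}M_r\to P_\sharp(F_0/F_m)$ is a map of finitely filtered spectra that is an equivalence on each layer. It follows that the cofiber of
\[
\bigvee_{r\le m}M_r\longrightarrow P_\sharp F_0=\Si(\cE_d/P)
\]
is equivalent to $P_\sharp F_m$, which lies in $\SH(e,e)$ by Step 1. Now pass to the colimit over $d$, and apply Step 2 and Lemma~\ref{lem:poly}.
\end{proof}

\begin{thm}
\label{thm:approx}
Let $\X\in O(c,q)$ with $c,q\ge1$.
\begin{enumerate}
\item The cofiber of $\Si C\X\to\Si Q\X$ lies in $\SH(c+2q,3q)$.
\item If $k$ has characteristic $0$, this cofiber is zero. Hence $\Si Q\X\simeq\bigvee_{r\ge1}\Si D_r\X$.
\item If $k$ has characteristic $0$ and $c,q\ge2$, then $C\X\to Q\X$ is an equivalence.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cS(c,q)$ be $0$ in characteristic $0$, and $\SH(c+2q,3q)$ otherwise. Suppose first that $\X=T^q\wedge Y_+$, with $Y$ affine and \'etale over an affine space. Take the colimit over $N$ in Proposition~\ref{prop:key}, and apply Theorem~\ref{thm:GP} and Lemma~\ref{lem:conf}(4). This shows that $K(\X)\in\SH((m+1)q,(m+1)q)$ for $m=2$, and for every $m$ in characteristic $0$. So $K(\X)\in\cS(q,q)$.

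By Zariski descent and Lemma~\ref{lem:dev}(1), the same holds for every smooth $Y$. By Lemma~\ref{lem:dev}(2), we get $K(S^{i+q\alpha}\wedge Y_+)\in\cS(i,q)$ for all $i\ge1$. For general $\X\in O(c,q)$, the space $\Sigma\X$ is built from these spaces with $i>c$. So $K(\Sigma\X)\in\cS(c+1,q)$, and therefore $K(\X)\in\cS(c,q)$. Together with Lemma~\ref{lem:conf}(2), this proves (1) and (2).

For (3), first take $\X=T^2\wedge Y_+$. Then $Q\X$ lies in $O(2,2)$. So does $C\X$, since it is built from Thom spaces. The cofiber $Q\X/C\X$ is stably trivial by (2), so it is contractible by Proposition~\ref{prop:whitehead}.

Repeating the second paragraph with $S^1$-spectra shows that $Q\X/C\X$ is $S^1$-stably trivial for every $\X\in O(2,2)$. The spaces $Q\X$ and $C\X$ are simply connected; for $C\X$ this follows from the description of its stalks. So the cofiber is contractible by Morel's Hurewicz theorem \cite[Theorem 6.57]{Mo}, and (3) follows by homotopy excision.
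\end{proof}

\section{The EHP sequence}
We first deduce the sequence for stabilization from Theorem~\ref{thm:approx}(1). Comparing the sequences for $\X$ and $A\wedge\X$ then gives the sequence for suspension by a sphere $A$. Section~\ref{ss:third} identifies its third term.

\subsection{Construction of the sequence}
For $A=S^{a+b\alpha}$ with $a,b\ge0$, put $\Omega^A=\underline{\mathrm{Map}}_*(A,-)$, and define a spectrum
\[
\cD^A\X=\fib\big(\Si D_2\X\longrightarrow A^{-1}\wedge\Si D_2(A\wedge\X)\big).
\]
The map is given by assembly, that is, by the diagonal $A\to\varpi_\otimes A$.

\begin{thm}
\label{thm:EHP}
Let $\X\in O(c,q)$ with $c,q\ge2$, and put $t=c+2\min(c,q)-2$.
\begin{enumerate}
\item There is a natural exact sequence
\[
\bpi_t(\X)\xrightarrow{\mathrm E}\bpi^s_t(\X)\xrightarrow{\mathrm H}\bpi^s_t(D_2\X)\xrightarrow{\mathrm P}\bpi_{t-1}(\X)\xrightarrow{\mathrm E}\cdots.
\]
\item Let $A=S^{a+b\alpha}$. Put $t'=t$ if $\min(c+a,q+b)>\min(c,q)$, for example if $a,b\ge1$, and put $t'=t-1$ otherwise. There is a natural exact sequence
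\[
\bpi_{t'}(\X)\xrightarrow{\mathrm E}\bpi_{t'+a+b\alpha}(A\wedge\X)\xrightarrow{\mathrm H}\bpi_{t'}(\cD^A\X)\xrightarrow{\mathrm P}\bpi_{t'-1}(\X)\xrightarrow{\mathrm E}\cdots.
\]
\end{enumerate}
\end{thm}

\begin{proof}
Put $\mu=\min(c,q)$ and $\W=Q\X/\X$. Scanning induces a map $D_2\X\to\W$. By Theorem~\ref{thm:approx}(1) and Lemma~\ref{lem:conf}(4), its stable cofiber lies in $\SH(c+2\mu,3q)$. Hence $\Si\W\in\SH(c+\mu,2q)$. Since $\W\in O(c,q)$, Proposition~\ref{prop:whitehead} gives $\W\in O(c+\mu,2q)$.

By homotopy excision, $\bpi_i(Q\X,\X)=0$ for $i<c+\mu$. Apply this conclusion to $\W$ in place of $\X$. Since $\min(c+\mu,2q)\ge2\mu$, it shows that $\bpi_i\W\to\bpi^s_i\W$ is bijective for $i\le c+3\mu-2$. Now consider the maps
\[
\bpi_i(Q\X,\X)\longrightarrow\bpi_i(\W)\longrightarrow\bpi_i^s(\W)\longleftarrow\bpi_i^s(D_2\X).
\]
Each is bijective for $i\le t$ and surjective for $i=t+1$. For the first map this is homotopy excision, since $2c+\mu-2\ge t$. The other two were treated above. The long exact sequence of the pair $(Q\X,\X)$ gives (1).

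For (2), consider the natural maps
\[
\fib(\X\to Q\X)\longrightarrow\Omega Q(Q\X/\X)\longleftarrow\Omega QD_2\X.
\]
Write them as $\Phi_1\X\to\Phi_2\X\leftarrow\Phi_3\X$. They commute with the assembly maps $\Phi_l\X\to\Omega^A\Phi_l(A\wedge\X)$. Let $\Psi_l$ be the fibers of the latter maps. Since $Q\X\simeq\Omega^AQ(A\wedge\X)$, the space $\Psi_1$ is the fiber of $\X\to\Omega^A(A\wedge\X)$. By definition, $\Psi_3=\Omega\,\Omega^\infty\cD^A\X$.

We have shown that the maps between the spaces $\Phi_l\X$ are bijective on $\bpi_j$ for $j\le t-1$, and surjective for $j=t$. Apply this also to $A\wedge\X\in O(c+a,q+b)$, and use $\bpi_j\Omega^A=(\bpi_{j+a})_{-b}$. The maps between the spaces $\Omega^A\Phi_l(A\wedge\X)$ are then bijective on $\bpi_j$ for
\[
j\le c+2\min(c+a,q+b)-3.
\]
In both cases of the statement, this bound is at least $t'$. By the five lemma,
\[
\bpi_j\Psi_1\cong\bpi_j\Psi_2\cong\bpi_j\Psi_3=\bpi_{j+1}\cD^A\X\qquad(j\le t'-1).
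\]
Substituting this in the long exact sequence of $\Psi_1\to\X\to\Omega^A(A\wedge\X)$ gives (2).
\end{proof}

\subsection{The third term}
\label{ss:third}

\begin{prop}
\label{prop:third}
There are natural equivalences $\cD^{T^N}\X\simeq\Si D_2^N\X$ for $N\ge1$, and $\cD^{S^1}\X\simeq\Si(\X\wedge\X)$.
\end{prop}

\begin{proof}
Work over $\Conf_2^M$ and let $M$ tend to infinity. Since $2$ is invertible, $\cO_I=\cO\oplus\ell$, where $\ell$ is the trace-zero line bundle. The diagonal $T^N\to\varpi_\otimes T^N$ is the $T^N$-suspension of the zero section $S^0\to\Th(\ell^{\oplus N})$. The stable fiber of the zero section is $B^M_+$, where $B^M$ is the complement of the zero section in $\ell^{\oplus N}$. Thus
\[
\cD^{T^N}\X=\colim_M(B^M)_\sharp\,\varpi_\otimes\Si\X.
\]
Passing to the center and the difference of two points identifies $\Conf_2^M$ with $\A^M\times(\A^M\smallsetminus0)/\{\pm1\}$. After removing the affine factor, $B^M$ becomes
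\[
\big((\A^M\smallsetminus0)\times(\A^N\smallsetminus0)\big)/\{\pm1\}.
\]
Project this to $(\A^N\smallsetminus0)/\{\pm1\}$. The projection is compatible with the double covers, and is Zariski locally trivial with fiber $\A^M\smallsetminus0$. In the colimit the fiber is contractible, and we obtain $\Si D_2^N\X$.

Similarly, the diagonal $S^1\to\varpi_\otimes S^1$ is the suspension of the map from $S^0$ to the cofiber of $I_+\to S^0$. So $\cD^{S^1}\X=\colim_MI_\sharp\,\Si(\X\wedge\X)$. Here $I$ is the scheme of ordered pairs of distinct points of $\A^M$, which becomes contractible in the colimit.
\end{proof}

Taking $A=T$ in Theorem~\ref{thm:EHP}(2) now gives the exact sequence of Theorem~\ref{intro:EHP}.

\section{Applications}
We make the sequence explicit for the spheres $T^n$, and then show that its range is optimal.

\subsection{The spheres $T^n$}

\begin{thm}
\label{thm:spheres}
Let $n\ge2$. There is an exact sequence, starting at $i=3n-2$, of the form
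\begin{multline*}
\bpi_i(T^n)\xrightarrow{\mathrm E}\bpi_{i+1+\alpha}(T^{n+1})\xrightarrow{\mathrm H}
\bpi^s_i(S^{2n+2n\alpha})\oplus\bpi^s_i(S^{2n+(2n+1)\alpha})\\
\xrightarrow{\mathrm P}\bpi_{i-1}(T^n)\xrightarrow{\mathrm E}\cdots.
\end{multline*}
In particular, there is an exact sequence
\[
\bpi_{2n+1+\alpha}(T^{n+1})\xrightarrow{\mathrm H}\KMW_{2n}\oplus\KMW_{2n+1}\xrightarrow{\mathrm P}\bpi_{2n-1}(T^n)\xrightarrow{\mathrm E}\bpi_{2n+\alpha}(T^{n+1})\to0.
\]
\end{thm}

\begin{proof}
The scheme $\Conf_2^1$ of separable monic quadratic polynomials is isomorphic to $\A^1\times\Gm$. Over it, $\cO_I$ is free with basis $1,u$. So $D_2^1(T^n)\simeq T^{2n}\wedge(\Gm)_+$, which is stably $S^{2n+2n\alpha}\vee S^{2n+(2n+1)\alpha}$. Apply Theorem~\ref{intro:EHP} with $c=q=n$. For the second sequence take $i=2n$, and use Morel's computation of the first non-zero homotopy sheaves of spheres \cite[Theorem 1.23]{Mo}.
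\end{proof}

\subsection{Optimality of the range}

\begin{prop}
\label{prop:sharp}
Let $k=\mathbb C$, $n\ge2$ and $\X=T^n\vee T^n$, so that $t=3n-2$. There is no exact sequence
\[
\bpi^s_{t+1}(D_2^1\X)\longrightarrow\bpi_t(\X)\xrightarrow{\mathrm E}\bpi_t(\Omega_\pone\Sigma_\pone\X).
\]
\end{prop}

\begin{proof}
Suppose there is one. Contract it $3n$ times and take sections over $k$; both operations are exact. Let $\iota_1,\iota_2$ be the two inclusions of $T^n$. The Whitehead product $[[\iota_1,\iota_2],\iota_1]$, defined as in \cite[\S4.1]{AWW}, lies in $\bpi_{t+3n\alpha}(\X)(k)$. Its simplicial suspension vanishes, so it is killed by $\mathrm E$. It has infinite order, because its complex realization has infinite order by Hilton's theorem.

On the other hand, $D_2^1\X$ is a wedge of three copies of $T^{2n}\wedge(\Gm)_+$. Stably, this is a wedge of spheres of weights $2n$ and $2n+1$, both less than $3n$. Over $\mathbb C$ the rational sphere spectrum is rational motivic cohomology \cite[\S16.2]{CD}, which vanishes in negative weights. So $\bpi^s_{t+1+3n\alpha}(D_2^1\X)(k)$ is a torsion group, and its image cannot contain the Whitehead product.
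\end{proof}

\end{document}
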